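\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\1}{\mathds 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\gr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\Vee}{V_{\rm ee}}
\newcommand{\Ven}{V_{\rm en}}
\newcommand{\Vnn}{V_{\rm nn}}
\newcommand{\Te}{T_{\rm e}}
\newcommand{\eU}{e_{\rm UEG}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\leq}{\leqslant}
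\renewcommand{\geq}{\geqslant}

\title{The Chandrasekhar Limit for Coulomb Matter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{White dwarfs, Chandrasekhar mass, stability of matter, local density approximation, uniform electron gas}

\begin{document}

\begin{abstract}
We study a star made of relativistic electrons and nuclei which interact through both Coulomb and Newton forces, in the limit of weak gravity at a fixed value of the fine structure constant. We prove that its ground state energy is given by hydrostatics with the exact equation of state of Coulomb matter, and we find the sharp asymptotics of the mass at which it collapses. This extends to white dwarfs the theorem of Lieb and Yau on neutral particles. For static nuclei the critical mass is strictly below Chandrasekhar's value, and we compute the shift to first order in the fine structure constant. It contains the lattice term predicted by Salpeter, with the energy of the classical uniform electron gas as its coefficient.
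\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A white dwarf is supported against its own gravity by the degeneracy pressure of its electrons. Chandrasekhar~\cite{Cha} found that this is only possible below the mass
\begin{equation}
M_{\rm Ch}\simeq 3.10\;Z^2\mu^{-2}G^{-3/2}.
\label{eq:MCh}
\end{equation}
Here $\hbar=c=1$, $G$ is Newton's constant, $Z$ is the nuclear charge and $\mu$ is the mass of a nucleus together with its $Z$ electrons. His calculation assumes that the star is neutral at every point, and then treats the electrons as a free gas. Salpeter~\cite{Sal} computed the Coulomb corrections to the pressure, and Hamada and Salpeter~\cite{HamSal} inserted them in the equation of hydrostatic equilibrium. These corrections lower the critical mass by a few percent.

Lieb and Yau~\cite{LieYau-87} derived Chandrasekhar's theory from many-body quantum mechanics, including the sharp critical mass, after earlier work of L\'evy-Leblond~\cite{Lev} and of Lieb and Thirring~\cite{LieThi}. Their theorem concerns one species of \emph{electrically neutral} particles. When the charges are included, the known results only place the critical mass between two different multiples of $G^{-3/2}$, see~\cite[Chap.~13]{LieSei}. Hertel, Narnhofer and Thirring~\cite{HerNarThi} treated both forces for non-relativistic fermions, but in a limit of infinite density where both act as mean fields. To our knowledge, the analogue of the Lieb--Yau theorem for a star made of electrons and nuclei has remained open. We prove it in this paper.

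The difficulty is that the Coulomb force is not weak. The physical limit is $G\to0$ with the fine structure constant $\alpha$ fixed. The Coulomb energy scales like the relativistic kinetic energy, so there is no density at which it becomes negligible. Each small piece of the star is thus a correlated Coulomb system whose ground state is unknown.

Our results are as follows. Let $E(K,G)$ be the ground state energy of $K$ nuclei and $ZK$ electrons, with the Hamiltonian~\eqref{eq:star} below. We assume that $\alpha$ lies strictly inside the range where relativistic matter is stable without gravity. For the physical value of $\alpha$ this covers all $Z\leq87$. Let $e(\rho)$ be the energy per unit volume of bulk Coulomb matter with $\rho$ nuclei per unit volume. It behaves like $\kappa\rho^{4/3}$ at high density, for some $\kappa>0$. In Theorem~\ref{thm:star} we show that
\begin{equation}
\lim\frac{E(K,G)}K=\inf_{\substack{\varrho\geq0\\ \int\varrho=1}}\left\{\int_{\R^3} e(\varrho(x))\,dx-\frac g2\iint_{\R^6}\frac{\varrho(x)\varrho(y)}{|x-y|}\,dx\,dy\right\}
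\label{eq:intro_energy}
\end{equation}
when $K\to\infty$ and $G\mu^2K^{2/3}\to g\in(0,\kappa/C_*)$. The constant $C_*\simeq1.092$ is defined in~\eqref{eq:HLS}. The largest stable mass $M_c(G)$ satisfies
\begin{equation}
\lim_{G\to0}G^{3/2}M_c(G)=\frac1{\mu^2}\left(\frac{\kappa}{C_*}\right)^{3/2}.
\label{eq:intro_mass}
\end{equation}
Local neutrality is one of the conclusions of the theorem. The nuclei may be dynamical or static. In the static case we prove in Theorem~\ref{thm:Salpeter} that
\begin{equation}
\lim_{G\to0}\frac{M_c(G)}{M_{\rm Ch}}=\left(1-\frac{4\,|\eU|}{3(3\pi^2)^{1/3}}\,\alpha Z^{2/3}-\frac\alpha\pi+o(\alpha)\right)^{3/2},
\label{eq:intro_Salpeter}
\end{equation}
where $\eU$ is the energy of the classical uniform electron gas. The remainder $o(\alpha)$ is non-positive for every admissible $\alpha$. Hence~\eqref{eq:MCh} is \emph{not} the limit of the many-body critical mass.

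The proof rests on an idea of Lewin, Lieb and Seiringer~\cite{LLS-18}. They observed that the Coulomb energy becomes exactly subadditive once the density is prescribed and the direct term is removed, because independent systems only interact through their mean densities. They combined this with a localization into grand-canonical cells and obtained the limit of slowly varying densities (see also~\cite{LLS-20}). For two species we prescribe instead that the \emph{mean charge density vanishes at every point}. The energy of such states is again exactly subadditive, and this is how we define $e$ in Section~\ref{sec:eos}. The constraint costs nothing in the bulk, since a cell placed at random in any neutral system has zero mean charge density. In Section~\ref{sec:LDA} we deduce a local density approximation in the form of an operator inequality, with a relative error which is uniform over all densities. It also shows that $e$ is the usual thermodynamic limit, in the sense of Lieb and Lebowitz~\cite{LieLeb}.

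The uniformity in the density is needed for~\eqref{eq:intro_mass}, because collapse is a scale invariant phenomenon. In Section~\ref{sec:star} we fix the scale by localizing in the radius of the smallest ball which contains a given small fraction of the nuclei. Below this radius gravity is negligible, and above it the local density approximation applies. Section~\ref{sec:Salpeter} is devoted to~\eqref{eq:intro_Salpeter}.

Several tools are borrowed. Averaging over the position of a smooth cell is the sliding method of Conlon, Lieb and Yau~\cite{CLY}, developed further in~\cite{GraSch,HLS}. The use of many cell sizes to reduce the error goes back to Fefferman~\cite{Fef} and Gregg~\cite{Gre}, see also~\cite{CotPet}. Our a priori bounds adapt the stability proof of Lieb and Yau~\cite{LieYau-88}. The exchange term in~\eqref{eq:intro_Salpeter} is the one derived for atoms and for Jellium in~\cite{Bac,GraSol}.

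As in~\cite{LieYau-87}, the temperature is zero, the kinetic energy is $\sqrt{p^2+m^2}$ and the forces are instantaneous. Nuclear reactions and general relativity are not part of the model. We do not discuss the existence or the uniqueness of minimizers in~\eqref{eq:intro_energy}.

\section{Definition of the equation of state}\label{sec:eos}

\subsection{The Hamiltonian and the stability of matter}

We fix masses $m,M>0$ and an integer $Z\geq1$, and we set $\mu=M+Zm$. There are $N$ electrons at positions $x_i$, which are fermions with two spin states, and $K$ nuclei at positions $R_j$. We write $X_a$ and $z_a\in\{-1,Z\}$ for the positions and charges of all the particles, and $q=ZK-N$ for the total charge. The system is \emph{neutral} if $q=0$. Let
$$\Vee=\sum_{i<i'}\frac1{|x_i-x_{i'}|},\qquad \Ven=\sum_{i,j}\frac1{|x_i-R_j|},\qquad \Vnn=\sum_{j<j'}\frac1{|R_j-R_{j'}|}$$
and $V=\Vee-Z\Ven+Z^2\Vnn$. Without gravity, the Hamiltonian is
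\begin{equation}
H=\sum_{i=1}^N\sqrt{p_i^2+m^2}+\sum_{j=1}^K\sqrt{\lambda P_j^2+M^2}+\alpha V,
\label{eq:H}
\end{equation}
where $p_i$ and $P_j$ are the momenta. It includes the rest masses. For $\lambda=1$ the nuclei are dynamical bosons or fermions, with any fixed spin. For $\lambda=0$ they are \emph{static}, and we regard them as spinless bosons. Both cases are treated together until Section~\ref{sec:Salpeter}. We denote by $H^0$ the operator~\eqref{eq:H} with $m=M=0$, and we let $\Te=\sum_i|p_i|$.

An \emph{$(N,K)$-state} is a density matrix with finite kinetic energy and finite $\av{\Vnn}$. Then $\av{\Vee}$ and $\av{\Ven}$ are finite by Kato's inequality $|x|^{-1}\leq\frac\pi2|p|$. Inequalities between operators are meant as inequalities for expectations in such states. A state \emph{lives in} a set $\Omega$ if all its particles are almost surely in $\Omega$. The kinetic energy is always that of the whole space. We write
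$$Q_\ell=(-\ell/2,\ell/2)^3,\qquad D(f)=\frac12\iint_{\R^6}\frac{f(x)f(y)}{|x-y|}\,dx\,dy.$$

Let $\alpha_*>0$ be any number such that $\Te+\alpha_*V\geq0$ for all $N$ and $K$. By~\cite[Thm.~2]{LieYau-88} one can take $\alpha_*=\min\{2/(\pi Z),1/94\}$. Our standing assumption is
$$0<\alpha<\alpha_*.$$
It implies that $H$ and $H^0$ are at least $1-\alpha/\alpha_*$ times their kinetic parts. Constants $c,C>0$ may depend on the parameters of~\eqref{eq:H}, but never on $N$ or $K$.

We need to know that the energy controls the clustering of the nuclei and the charge fluctuations. Let $\delta_j$ be the distance from $R_j$ to the nearest other nucleus, and define
$$\Sigma=\sum_{j=1}^K\frac1{\delta_j},\qquad S(k)=\sum_az_ae^{-ik\cdot X_a},\qquad \cD_\ell=\int_{\R^3}\frac{|S(k)|^2}{k^2(1+\ell^2k^2)}\,dk.$$
The distance to an empty set is infinite by convention.

\begin{lemma}[A priori bounds]\label{lem:apriori}
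There are constants $C_0$ and $C$, depending only on $Z$, such that $\cA:=V+C_0\Te$ satisfies
\begin{equation}
\Te+\Sigma\leq C\cA,\qquad \cD_\ell\leq C\cA+C\,\frac{N+K}\ell
\label{eq:apriori}
\end{equation}
for all $\ell>0$ and all fixed positions of the nuclei. Moreover, $\cA$ stays non-negative if $Z$ is replaced in $V$ by a real number $Z'$ with $|Z'-Z|\leq1/2$.
\end{lemma}

\begin{proof}
Let $d(x)$ be the distance from $x$ to the nearest nucleus. The electrostatic inequality of Lieb and Yau~\cite[Thm.~6]{LieYau-88} gives, for all real $Z>0$,
\begin{equation}
V\geq-(2Z+1)\sum_i\frac1{d(x_i)}+\frac{Z^2}4\Sigma.
\label{eq:LY}
\end{equation}
Cut $\R^3$ into cells by an isotropic Poisson process of planes, normalized so that the number of planes separating $x$ from $y$ has mean $|x-y|/\ell$. These two points then share a cell with probability $e^{-|x-y|/\ell}$. We apply~\eqref{eq:LY} to the particles of each cell and average. Removing nuclei can only increase $d$, and $e^{-\delta/\ell}/\delta\geq1/\delta-1/\ell$, so that
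$$\sum_{a<b}z_az_b\frac{e^{-|X_a-X_b|/\ell}}{|X_a-X_b|}\geq-(2Z+1)\sum_i\frac1{d(x_i)}+\frac{Z^2}4\Big(\Sigma-\frac K\ell\Big).$$
The function $(1-e^{-|x|/\ell})/|x|$ equals $1/\ell$ at the origin and has the Fourier transform $4\pi k^{-2}(1+\ell^2k^2)^{-1}$. Therefore
\begin{equation}
V\geq\frac{\cD_\ell}{4\pi^2}+\frac{Z^2}4\Sigma-(2Z+1)\sum_i\frac1{d(x_i)}-C\,\frac{N+K}\ell.
\label{eq:LY2}
\end{equation}

To bound the attraction we may assume $K\geq2$, since Kato's inequality suffices otherwise. The balls $B_j=B(R_j,\delta_j/2)$ are disjoint. Kato's inequality, the extension theorem for $H^{1/2}$ on a ball and scaling give
$$\int_{B_j}\frac{|u(x)|^2}{|x-R_j|}\,dx\leq C\iint_{B_j\times B_j}\frac{|u(x)-u(y)|^2}{|x-y|^4}\,dx\,dy+\frac C{\delta_j}\int_{B_j}|u|^2.$$
The double integrals add up to at most $2\pi^2\av{u,|p|u}$. Thus $1/d\leq C|p|+U$, where $U=C/\delta_j$ on $B_j$ and $U=1/d$ outside the balls. Since $\int_{B_j^c}|x-R_j|^{-4}dx=8\pi/\delta_j$, we have $\int U^4\leq C\Sigma$. Daubechies' inequality~\cite{Dau}, $\tr(|p|-U)_-\leq C\int U^4$, yields
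$$\sum_iU(x_i)\leq s^{-1}\Te+Cs^3\Sigma\qquad\text{for all }s>0.$$
For small $s$ we obtain $(2Z+1)\sum_id(x_i)^{-1}\leq C\Te+Z^2\Sigma/8$. We insert this in~\eqref{eq:LY2} and take $C_0$ large. This proves the second bound in~\eqref{eq:apriori}. The first follows by dropping $\cD_\ell$ and letting $\ell\to\infty$. All the constants are uniform for $Z$ in compact subsets of $(0,\infty)$, which gives the last assertion.
\end{proof}

We will often use that, since $0<\alpha<\alpha_*$,
\begin{equation}
\pm V\leq C\cA,\qquad \cA\leq CH^0,\qquad H^0\leq H\leq H^0+mN+MK,\qquad N+K\leq CH.
\label{eq:compare}
\end{equation}

\subsection{Subadditivity}

A \emph{grand-canonical state} is a mixture $\Gamma=\bigoplus_{N,K}w_{N,K}\Gamma_{N,K}$ of $(N,K)$-states, with probabilities $w_{N,K}$, such that $\av{H+N^2+K^2}_\Gamma<\infty$. We call it \emph{locally neutral} if its electronic and nuclear one-particle densities satisfy
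$$\rho^{\rm el}_\Gamma(x)=Z\rho^{\rm nuc}_\Gamma(x)\qquad\text{for almost all }x.$$
These densities then have finite Coulomb energy, because $\int(\rho_\Gamma^{\rm el})^{4/3}\leq C\av{\Te}_\Gamma$ by~\cite{Dau}. The next lemma is the two-component version of~\cite[Lemma~2.5]{LLS-18}.

\begin{lemma}[Locally neutral states do not interact]\label{lem:sub}
Let $\Gamma_1,\dots,\Gamma_n$ be locally neutral states living in disjoint sets. Their product $\Gamma$ is locally neutral, and $\av H_\Gamma=\sum_i\av H_{\Gamma_i}$. The same holds for $H^0$.
\end{lemma}

\begin{proof}
The product is formed by drawing the particle numbers of the $\Gamma_i$ independently, and by taking the tensor product of the corresponding states, symmetrized or antisymmetrized in each species. For each outcome, the number of particles of each species in each set is fixed. The parts of the kinetic energy which move a particle between two sets therefore have zero expectation, and the kinetic energies add. Since the supports are disjoint, the interaction between two factors is the Coulomb interaction of their mean charge densities. Its average over the outcomes vanishes, by independence and local neutrality.
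\end{proof}

\subsection{The energy of locally neutral matter}

For $\rho\geq0$ and $\ell>0$ we set
$$e_\ell(\rho):=\inf\Big\{\ell^{-3}\av H_\Gamma\ :\ \Gamma\text{ is locally neutral, lives in }Q_\ell,\text{ and }\av K_\Gamma=\rho\ell^3\Big\}.$$

\begin{theorem}[Equation of state]\label{thm:eos}
The limit
$$e(\rho):=\lim_{\ell\to\infty}e_\ell(\rho)=\inf_{\ell>0}e_\ell(\rho)$$
exists and is finite. The function $e$ is convex, $e(\rho)/\rho$ is non-decreasing, $e(\rho)/\rho^{4/3}$ is non-increasing, and $b:=\lim_{\rho\to0}e(\rho)/\rho>0$. With $H^0$ in place of $H$, the limit equals $\kappa\rho^{4/3}$ for some $\kappa>0$, and
\begin{equation}
\kappa\rho^{4/3}\leq e(\rho)\leq\kappa\rho^{4/3}+\mu\rho.
\label{eq:e_bounds}
\end{equation}
\end{theorem}

\begin{proof}
Mixing states shows that $e_\ell$ is convex. It is non-negative and vanishes at $0$, hence it is non-decreasing. Lemma~\ref{lem:sub} gives $e_{n\ell}\leq e_\ell$ for integers $n\geq1$. Shrinking a state by a factor $s\geq1$ multiplies its energy by at most $s$, so that
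\begin{equation}
e_{\ell/s}(s^3\rho)\leq s^4e_\ell(\rho).
\label{eq:scaling}
\end{equation}
With $n=\lceil L/\ell\rceil$ and $s=n\ell/L$ we find $e_L(\rho)\leq e_L(s^3\rho)\leq s^4e_\ell(\rho)$. Since $s\to1$ as $L\to\infty$, the limit exists and equals the infimum. To see that it is finite, choose $\ell$ with $\rho\ell^3=1/(Z+1)$, and mix a single electron and a single nucleus with the same orbital, in the proportion $Z:1$.

The two monotonicity statements follow from convexity and from~\eqref{eq:scaling}, and $b>0$ because $K\leq CH$. For $H^0$ there is equality in~\eqref{eq:scaling}, so the limit has the form $\kappa\rho^{4/3}$. We have $\kappa>0$ since $\av{H^0}\geq c\int(\rho^{\rm el})^{4/3}\geq c\rho^{4/3}\ell^3$. Finally,~\eqref{eq:e_bounds} follows from~\eqref{eq:compare}.
\end{proof}

\section{The local density approximation}\label{sec:LDA}

We smear the nuclei over balls of radius $r$, and call
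$$\rho_r(x):=\frac3{4\pi r^3}\sum_{j=1}^K\1\big(|x-R_j|<r\big)$$
the resulting density. It depends on the positions $R_j$, so that $\int e(\rho_r)$ is a multiplication operator.

\begin{theorem}[Local density lower bound]\label{thm:LDA}
For every $\eps>0$ there is an $r_\eps$ such that
\begin{equation}
\boxed{H\geq(1-\eps)\int_{\R^3}e\big(\rho_r(x)\big)\,dx}
\label{eq:LDA}
\end{equation}
for all $r\geq r_\eps$, all $K$ and $N=ZK$.
\end{theorem}

Only global neutrality is assumed. There is no container, and the density may be arbitrarily small or large. In the proof we localize twice. The first localization produces cells with well-defined particle numbers, which may be charged. The second one, at a smaller scale adapted to the density of each cell, produces locally neutral states.

\begin{proof}
We take $\eps$ small and prove~\eqref{eq:LDA} with $C\eps$ in place of $\eps$.

\medskip
\noindent\textbf{Step 1. Sliding cells.}
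Fix $\theta\in C_c^\infty(Q_1)$ with $0\leq\theta\leq1$ and $\int\theta^4\geq1-\eps$. Given $\ell$, let $\theta_y(x)=\theta((x-y)/\ell)$. We denote by $\Gamma_y$ the localization of a state $\Gamma$ by $\theta_y$, see~\cite{HLS,Lew}. This is the grand-canonical state whose reduced density matrices are those of $\Gamma$, multiplied on both sides by $\theta_y$ in every variable. The positions of its particles are distributed like those of $\Gamma$, after each particle has been kept independently with probability $\theta_y(X_a)^2$.

\begin{lemma}[Sliding inequality]\label{lem:slide}
There is an integer $J$, depending only on $\eps$, $\theta$ and $Z$, with the following property. For every grand-canonical state $\Gamma$ and every $\ell_0>0$ there is an $\ell\in\{\ell_0,2\ell_0,4\ell_0,\dots,2^J\ell_0\}$ such that
\begin{align}
\int_{\R^3}\av V_{\Gamma_y}\frac{dy}{\ell^3}&\leq\av V_\Gamma+C\eps\av\cA_\Gamma+\frac\eps{\ell_0}\av{N+K}_\Gamma,\label{eq:slideV}\\
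\int_{\R^3}\av H_{\Gamma_y}\frac{dy}{\ell^3}&\leq(1+C\eps)\av H_\Gamma+\frac{C_\eps}{\ell_0}\av{N+K}_\Gamma.\label{eq:slideH}
\end{align}
The constant $C$ in~\eqref{eq:slideV} depends only on $Z$.
\end{lemma}

\begin{proof}
Let $h(x)=\int\theta(y)^2\theta(x+y)^2dy$ and $w(x)=(h(x)-h(0))/|x|$. The left side of~\eqref{eq:slideV} is the expectation in $\Gamma$ of
\begin{equation}
h(0)V+\sum_{a<b}\frac{z_az_b}\ell\, w\Big(\frac{X_a-X_b}\ell\Big).
\label{eq:slid}
\end{equation}
The function $h$ is smooth, even and compactly supported. Hence $w$ is continuous, $w(0)=0$, and
$$\widehat w(k)=\int e^{-ik\cdot x}w(x)\,dx=\frac1{2\pi^2}\int\widehat h(p)\left(\frac1{|k-p|^2}-\frac1{|k|^2}\right)dp.$$
This is the difference of a bounded function and $4\pi h(0)/k^2$. For $|k|\geq1$ we expand the bracket to second order on $\{|p|<|k|/2\}$. The linear term cancels because $\widehat h$ is even, and the rapid decay of $\widehat h$ gives $|\widehat w(k)|\leq C_\eps|k|^{-4}$. Thus $\widehat w$ is integrable and $\widehat w(k)\leq C_\eps(1+k^2)^{-2}$. Since $w(0)=0$, the sum in~\eqref{eq:slid} is at most
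$$C_\eps\int\frac{\ell^2}{(1+\ell^2k^2)^2}\,|S(k)|^2\,dk.$$
These non-negative quantities can be summed over all dyadic scales:
$$\sum_{j\geq0}\frac{4^j\ell_0^2}{(1+4^j\ell_0^2k^2)^2}\leq\frac C{k^2(1+\ell_0^2k^2)}.$$
For one of the first $J$ scales the expectation is therefore at most $C_\eps J^{-1}\av{\cD_{\ell_0}}_\Gamma$. We use~\eqref{eq:apriori} and take $J$ large. Together with $(h(0)-1)V\leq\eps C_0\Te$, this gives~\eqref{eq:slideV}.

If $t\geq0$ is a $1$-Lipschitz function, then
\begin{equation}
\int\theta_y\,t(p)\,\theta_y\,\frac{dy}{\ell^3}=\int t(p+k/\ell)\,|\widehat\theta(k)|^2\frac{dk}{(2\pi)^3}\leq t(p)+\frac{C_\eps}\ell.
\label{eq:slideT}
\end{equation}
This applies to both kinetic energies, and~\eqref{eq:slideH} follows by~\eqref{eq:compare}.
\end{proof}

\noindent\textbf{Step 2. Construction of a locally neutral state.}
Let $\Gamma$ be an $(N,K)$-state living in $Q_L$, let $\ell_0>0$, and take $\ell$ from Lemma~\ref{lem:slide}. We claim that
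\begin{equation}
(1+C\eps)\av H_\Gamma+\mu|q|+C_\eps\frac{N+K}{\ell_0}\geq v\,e\Big(\frac{(1-\eps)K}v\Big),\qquad v:=(L+\ell)^3+|q|\ell^3.
\label{eq:neutralize}
\end{equation}
Translate each $\Gamma_y$ back to $Q_\ell$ and integrate over $y\in Q_{L+\ell}$ with the measure $dy/\ell^3$. The result is a mixture of total weight $(L+\ell)^3/\ell^3$. Its electronic and nuclear densities are exactly $N\ell^{-3}\theta_0^2$ and $K\ell^{-3}\theta_0^2$.

If $q>0$, we add to this mixture the state of a single electron in the normalized orbital $\theta_0/\|\theta_0\|_2$, with weight $q\int\theta^2$. If $q<0$, we add a single nucleus in this orbital, with weight $|q|Z^{-1}\int\theta^2$. The added energy is at most $|q|(\mu+C_\eps/\ell)$. We then add the vacuum until the total weight is $v/\ell^3$, and normalize. We have obtained a locally neutral state in $Q_\ell$ with at least $(1-\eps)K\ell^3/v$ nuclei on average. Since $e_\ell\geq e$ and $e$ is non-decreasing,~\eqref{eq:neutralize} follows from~\eqref{eq:slideH}.

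\medskip
\noindent\textbf{Step 3. A chemical potential for the charge.}
Next we show that there is a $\nu\in\R$, independent of $\eps$, such that
\begin{equation}
H-\nu q\geq bK\qquad\text{for all $N$ and $K$.}
\label{eq:nu}
\end{equation}
Let $f(N,K)$ be the infimum of $\av H-bK$ over all $(N,K)$-states. It suffices to use states living in bounded sets. By placing two of them far apart, we see that $f$ is subadditive. When $q=0$, we use $e(\rho)\geq b\rho$ in~\eqref{eq:neutralize} and let $\ell_0\to\infty$, then $\eps\to0$. This gives $f(ZK,K)\geq0$.

Now consider two pairs $(N,K)$ with charges $q_+>0>q_-$, on which $f$ takes the values $f_+$ and $f_-$. Taking $|q_-|$ copies of the first and $q_+$ copies of the second gives a neutral system. Hence $|q_-|f_++q_+f_-\geq0$, that is, $f_-/q_-\leq f_+/q_+$. Any $\nu$ between the supremum of the left side and the infimum of the right side satisfies~\eqref{eq:nu}.

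\medskip
\noindent\textbf{Step 4. A bound in a cube, for all particle numbers.}
We claim that there is an $L_\eps\geq1$ such that
\begin{equation}
(1+C\eps)\av H_\Gamma-\nu q\geq(1-C\eps)L^3e(K/L^3)
\label{eq:cube}
\end{equation}
for all $L\geq L_\eps$, all $N,K$ and all $(N,K)$-states $\Gamma$ living in $Q_L$.

Let $\rho=K/L^3$, and choose $\rho_\eps>0$ with $(1-\eps)e(\rho_\eps)\leq b\rho_\eps$. If $\rho\leq\rho_\eps$, or if $\eps\av H_\Gamma\geq L^3e(\rho)$, the claim follows from~\eqref{eq:nu}. In the remaining case we have, by~\eqref{eq:e_bounds},
$$K\geq\rho_\eps L^3,\qquad\av H_\Gamma\leq C_\eps K^{4/3}/L.$$
Take $\varphi\in C_c^\infty(\R^3)$ equal to $1$ on $Q_1$. Then $q=\sum_az_a\varphi(X_a/L)$, and the Cauchy--Schwarz inequality in Fourier space gives $q^2\leq CL\,\cD_L$. By~\eqref{eq:apriori} and~\eqref{eq:compare} we deduce that $q^2\leq CL\av H_\Gamma$, hence
$$|q|\leq C_\eps K^{2/3}.$$
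We now apply~\eqref{eq:neutralize} with $\ell_0=LK^{-1/4}$. As $L\to\infty$ at fixed $\eps$, the number $K$ tends to infinity, and we have uniformly
$$v=L^3\big(1+O(K^{-1/12})\big),\qquad |q|=o(K),\qquad\frac{N+K}{\ell_0}=o\Big(\frac{K^{4/3}}L\Big).$$
The last two quantities are $o(L^3e(\rho))$, because $e(\rho)\geq\max\{b\rho,\kappa\rho^{4/3}\}$. Since $e(s\rho)\geq s^{4/3}e(\rho)$ for $s\leq1$, we obtain~\eqref{eq:cube}.

\medskip
\noindent\textbf{Step 5. Conclusion.}
Let $\Gamma$ be a $(ZK,K)$-state. We use~\eqref{eq:slideH} with $\ell_0=\max\{L_\eps,C_\eps/\eps\}$, and apply~\eqref{eq:cube} to every component of every $\Gamma_y$. The term with $\nu$ disappears, since $\int\av q_{\Gamma_y}dy=0$ by neutrality. We find
$$(1+C\eps)\av H_\Gamma\geq\int\av{e(K/\ell^3)}_{\Gamma_y}dy\geq\av{\int e\Big(\ell^{-3}\sum_j\theta_y(R_j)^2\Big)dy}_\Gamma.$$
The second step is Jensen's inequality for the random deletion of particles, at fixed positions $R_j$. By Jensen's inequality again, the last integral does not increase if we convolve the argument of $e$ with the uniform probability on $B(0,r+\ell)$. The convolved function is at least $(1-\eps)(r/(r+\ell))^3\rho_r$. For $r\geq2^J\ell_0/\eps$ this is at least $(1-4\eps)\rho_r$, and the bound $e(s\rho)\geq s^{4/3}e(\rho)$ ends the proof.
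\end{proof}

The matching upper bound comes from subadditivity.

\begin{theorem}[Trial states for slowly varying densities]\label{thm:trial}
Let $\varrho\geq0$ be constant on each of finitely many disjoint cubes and zero elsewhere, with $\int\varrho=1-\delta$ and $0<\delta<1$. Let $U$ be a finite union of cubes at positive distance from $\supp\varrho$. For large $K$ there are $(ZK,K)$-states living in $K^{1/3}(U\cup\supp\varrho)$ such that
\begin{align}
\limsup_{K\to\infty}\frac{\av H}K&\leq\int_{\R^3} e(\varrho)+C\delta\Big(1+(\delta/|U|)^{1/3}\Big),\label{eq:trialH}\\
\liminf_{K\to\infty}\frac{\av{\Vnn}}{K^{5/3}}&\geq D(\varrho).\label{eq:trialV}
\end{align}
\end{theorem}

\begin{proof}
For each value $\rho_i>0$ of $\varrho$, fix a locally neutral state in a cube $Q_{\ell_i}$ which nearly attains $e(\rho_i)$. We pack the corresponding dilated cube with translates of $Q_{\ell_i}$, up to a boundary layer of bounded width. We put a copy of the state in each cell and draw the particle numbers independently. Each outcome $\omega$ gives a product state with $K_\omega$ nuclei and charge $q_\omega$. By Lemma~\ref{lem:sub}, if the cell states are chosen well enough,
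$$\bE\av H_\omega\leq K\Big(\int e(\varrho)+\delta\Big).$$
There are $O(K)$ cells and $\bE q_\omega=0$. By Chebyshev's inequality, the event
$$\cG=\Big\{|K_\omega-(1-\delta)K|\leq\delta K/2,\quad|q_\omega|\leq K^{5/9}\Big\}$$
has probability tending to $1$.

On $\cG$ we add the missing $K-K_\omega$ nuclei and $Z(K-K_\omega)+q_\omega$ electrons. They can be grouped into at most $2\delta K$ neutral atoms and at most $n=\lfloor2K^{5/9}\rfloor$ single particles. Fix at least $3\delta K$ disjoint balls of radius $c(|U|/\delta)^{1/3}$ in $K^{1/3}U$, and reserve $n$ of them, with centers $y_1,\dots,y_n$, for the single particles. Each atom or single particle is placed in its own ball, in a rotation invariant mixed state of energy at most $C(1+(\delta/|U|)^{1/3})$.

By Newton's theorem the atoms interact with nothing. The mutual interaction of the single particles is $O(n^{5/3})=o(K)$. Their interaction with the cells is at most $Z\sum_{i\leq n}|\phi_\omega(y_i)|$, where $\phi_\omega$ is the potential of the mean charge of the cells for the outcome $\omega$. Each $\phi_\omega(y_i)$ is a sum of $O(K)$ independent centered variables of variance $O(K^{-2/3})$. The expectation of this interaction is thus $O(nK^{1/6})=o(K)$.

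Our trial state is the average of the completed states, conditionally on $\cG$. Since $\av H_\omega\geq0$, conditioning increases its expectation at most by the factor $1/\bP(\cG)$, and~\eqref{eq:trialH} follows. By the law of large numbers, the measure $K^{-1}\sum\delta_{R_j/K^{1/3}}$ formed with the nuclei of the cells converges weakly to $\varrho$, in probability. We obtain~\eqref{eq:trialV} by replacing $|x|^{-1}$ with $\min\{|x|^{-1},A\}$, and letting $K\to\infty$, then $A\to\infty$.
\end{proof}

The two theorems identify $e$ with the usual bulk energy.

\begin{corollary}[Thermodynamic limit]
Let $\Omega$ be a bounded open set with $|\partial\Omega|=0$ and $|\Omega|=1/\rho$. The lowest energy of $(ZK,K)$-states living in $K^{1/3}\Omega$, divided by the volume $K|\Omega|$, converges to $e(\rho)$.
\end{corollary}

\begin{proof}
For the lower bound, use~\eqref{eq:LDA} and Jensen's inequality on the set $K^{1/3}\Omega+B(0,r_\eps)$. For the upper bound, apply Theorem~\ref{thm:trial} with $\varrho$ equal to $\rho$ on a union of cubes in $\Omega$, and with $U\subset\Omega$ such that $|U|\geq\delta|\Omega|/2$. Then let $\delta\to0$.
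\end{proof}

\section{Limit of weak gravity}\label{sec:star}

In this section $N=ZK$. The Hamiltonian of the star is
\begin{equation}
\cH=H-GV_{\rm grav},\qquad V_{\rm grav}=m^2\Vee+mM\Ven+M^2\Vnn,
\label{eq:star}
\end{equation}
and $E(K,G)$ is the infimum of $\av\cH$ over all $(ZK,K)$-states. If $E(K,G)=-\infty$, then $E(K+1,G)=-\infty$, as one sees by adding a distant atom. The \emph{critical mass} is
$$M_c(G):=\mu\,\sup\{K\ :\ E(K,G)>-\infty\}.$$

The hydrostatic energy and its infimum are
$$\cE_g(\varrho)=\int_{\R^3} e(\varrho)-gD(\varrho),\qquad I(g)=\inf\Big\{\cE_g(\varrho)\ :\ 0\leq\varrho\in L^{4/3},\ \int\varrho=1\Big\}.$$
Let $C_*\simeq1.092$ be the best constant in the inequality~\cite{LieOxf,LieYau-87}
\begin{equation}
D(\varrho)\leq C_*\Big(\int\varrho\Big)^{2/3}\int\varrho^{4/3},
\label{eq:HLS}
\end{equation}
and set $g_c=\kappa/C_*$. By~\eqref{eq:e_bounds} and scaling, $I(g)$ is finite for $g\leq g_c$ and equals $-\infty$ for $g>g_c$. It is concave, hence continuous on $(0,g_c)$.

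\begin{theorem}[Energy and critical mass of a white dwarf]\label{thm:star}
Assume that $0<\alpha<\alpha_*$. Let $K\to\infty$ and $G\to0$ in such a way that $g_K:=G\mu^2K^{2/3}\to g\in(0,\infty)$.
\begin{itemize}
\item[(i)] If $g>g_c$, then $E(K,G)=-\infty$ for $K$ large enough.
\item[(ii)] If $g<g_c$, then $E(K,G)/K\to I(g)$.
\item[(iii)] Let $g<g_c$, and let $r=r_K\to\infty$ with $r=o(K^{1/3})$. Set $\varrho(x)=\rho_r(K^{1/3}x)$, and define $\varrho^{\rm el}$ in the same way from the electrons. In any sequence of states with $\av\cH=E(K,G)+o(K)$, we have
$$\av{\cE_g(\varrho)}\to I(g),\qquad\av{D(\varrho^{\rm el}-Z\varrho)}=O(K^{-2/3}).$$
\end{itemize}
In particular,
\begin{equation}
\boxed{\lim_{G\to0}G^{3/2}M_c(G)=\frac1{\mu^2}\left(\frac\kappa{C_*}\right)^{3/2}.}
\label{eq:mass}
\end{equation}
\end{theorem}

We have $\cE_g(\varrho)\geq I(g)$ for every configuration. Part~(iii) therefore says that, with probability tending to one, the observed density of the nuclei nearly minimizes the hydrostatic energy, and the electrons follow it.

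\begin{proof}
The limit~\eqref{eq:mass} is a consequence of (i) and (ii).

\medskip
\noindent\textbf{Step 1. Moving the mass of the electrons to the nuclei.}
Let $A\subset\{1,\dots,K\}$. We spread a unit mass uniformly over each of the disjoint balls $B(R_j,\delta_j/2)$ with $j\in A$. Newton's theorem and~\eqref{eq:HLS} give
\begin{equation}
\sum_{\substack{j,j'\in A\\ j<j'}}\frac1{|R_j-R_{j'}|}\leq C|A|^{2/3}\sum_{j\in A}\frac1{\delta_j}.
\label{eq:cluster}
\end{equation}
In particular $\Vnn\leq CK^{2/3}\cA$. Let $Y=\Ven-2Z\Vnn$. Replacing $Z$ by $Z+t$ turns $V$ into $V-tY+t^2\Vnn$. By Lemma~\ref{lem:apriori} we thus have $tY\leq\cA+t^2\Vnn$ for $|t|\leq1/2$. The choice $t=\pm K^{-1/3}/2$ gives $\pm Y\leq CK^{1/3}\cA$. From the identity
$$V_{\rm grav}=\mu^2\Vnn+m^2V+m\mu Y$$
and from $G=O(K^{-2/3})$, we conclude that
\begin{equation}
\pm\Big(\cH-H+g_KK^{-2/3}\Vnn\Big)\leq CK^{-1/3}H.
\label{eq:reduce}
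\end{equation}

\medskip
\noindent\textbf{Step 2. Upper bound and collapse.}
The functional $\cE_g$ is continuous on non-negative functions in $L^1\cap L^{4/3}$, so $I(g)$ can be computed with step functions $\varrho$. We apply Theorem~\ref{thm:trial} to $(1-\delta)\varrho$ with $|U|=\delta$, use~\eqref{eq:reduce}, and let $\delta\to0$. For every $g>0$ this gives
\begin{equation}
\limsup\frac{E(K,G)}K\leq I(g).
\label{eq:upper}
\end{equation}
If $g>g_c$, then for large $K$ there is a state with $\av{H^0-GV_{\rm grav}}\leq\av\cH<0$. After shrinking it by a factor $s$, its energy is at most $s\av{H^0-GV_{\rm grav}}+\mu K$. This tends to $-\infty$ as $s\to\infty$, which proves (i).

\medskip
\noindent\textbf{Step 3. Localization in the size of the star.}
Fix a small $\eta>0$ and assume $\eta K\geq2$. Let $\gr=\gr(R_1,\dots,R_K)$ be the smallest radius of a closed ball containing at least $\eta K$ nuclei. This function is symmetric, homogeneous of degree one, and $1$-Lipschitz in each variable. Since $\Vnn\geq\eta^2K^2/(8\gr)$, Step~1 gives
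\begin{equation}
\frac1\gr\leq C\eta^{-2}K^{-4/3}H^0.
\label{eq:size}
\end{equation}

For $r>0$, let $W_r$ be the part of $\Vnn$ which comes from the pairs at distance less than $2r$. By Newton's theorem,
\begin{equation}
\Vnn\leq D(\rho_r)+W_r.
\label{eq:split}
\end{equation}
Each pair in $W_r$ lies in one of the balls $B(z,3r)$ with $z\in r\Z^3$, and these balls have bounded overlap. When $\gr>3r$, each of them contains fewer than $\eta K$ nuclei. Then~\eqref{eq:cluster} gives $W_r\leq C(\eta K)^{2/3}\Sigma$, and so
\begin{equation}
W_r\leq C(\eta K)^{2/3}H^0\qquad\text{on states supported in }\{\gr>3r\}.
\label{eq:short}
\end{equation}

Choose $\chi\in C_c^\infty((-1,1))$ with $\sum_{n\in\Z}\chi(\cdot-n)^2=1$, and let $u_n=\chi(\log\gr-n)$. We claim that
\begin{equation}
\sum_nu_nHu_n\leq H+\frac{CK}\gr\leq\big(1+C\eta^{-2}K^{-1/3}\big)H,
\label{eq:IMS}
\end{equation}
and likewise for $H^0$. The second inequality is~\eqref{eq:size}. For the first, only the kinetic energy of dynamical nuclei has to be considered. Recall from~\cite[Thm.~7.12]{LieLos} that
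$$\av{\psi,(\sqrt{P^2+M^2}-M)\psi}=\iint k_M(R-R')|\psi(R)-\psi(R')|^2\,dR\,dR',$$
where $0\leq k_M(x)\leq k_0(x)=(2\pi^2)^{-1}|x|^{-4}$. Let a prime indicate that one variable $R_j$ is replaced by $R_j'$. Then
$$\sum_n|u_n\psi-u_n'\psi'|^2\leq|\psi-\psi'|^2+\frac{|\psi|^2+|\psi'|^2}2\sum_n(u_n-u_n')^2.$$
The terms with $|\psi|^2$ and $|\psi'|^2$ contribute equally, by symmetry. The Lipschitz property of $\gr$ gives $\sum_n(u_n-u_n')^2\leq C\min\{1,|R_j-R_j'|^2/\gr^2\}$. The integral of this bound against $k_0(R_j-R_j')\,dR_j'$ is $C/\gr$. Summing over $j$ proves~\eqref{eq:IMS}.

\medskip
\noindent\textbf{Step 4. The sharp bound on the gravitational energy.}

\begin{lemma}\label{lem:sharp}
For $N=ZK$ and $K\to\infty$ we have $\Vnn\leq\big(g_c^{-1}+o(1)\big)K^{2/3}H^0$.
\end{lemma}

\begin{proof}
Fix $\eps$ and $\eta$, and let $r=r_\eps$ be given by Theorem~\ref{thm:LDA}. Consider first a state supported in $\supp u_n$. Both sides of the inequality scale in the same way under dilations, so we may assume that $4r\leq\gr\leq30r$ on the support. By~\eqref{eq:size} the rest masses are then negligible:
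$$H\leq H^0+\mu K\leq\big(1+Cr\eta^{-2}K^{-1/3}\big)H^0.$$
From~\eqref{eq:HLS},~\eqref{eq:e_bounds} and~\eqref{eq:LDA} we get
$$D(\rho_r)\leq\frac{K^{2/3}}{g_c}\int e(\rho_r)\leq\frac{K^{2/3}}{(1-\eps)g_c}\,H.$$
With~\eqref{eq:split} and~\eqref{eq:short}, this gives
$$u_n\Vnn u_n\leq\Big(\frac1{(1-\eps)g_c}+C\eta^{2/3}+o(1)\Big)K^{2/3}\,u_nH^0u_n,$$
uniformly in $n$. We sum over $n$ using~\eqref{eq:IMS}. Since $\eps$ and $\eta$ are arbitrary, the lemma follows.
\end{proof}

\noindent\textbf{Step 5. Lower bound.}
Let $g<g_c$, fix $\delta>0$ with $(1+\delta)g<g_c$, and let $r=r_K$ be as in (iii). We prove the slightly stronger bound
\begin{equation}
\cH-\delta g_KK^{-2/3}W_r\geq K\big(I(g)-o(1)\big).
\label{eq:lower}
\end{equation}
For fixed $\eta$,~\eqref{eq:reduce} and~\eqref{eq:IMS} show that the left side is at least $\sum_nu_nBu_n$, where
$$B=(1-o(1))H-g_KK^{-2/3}(\Vnn+\delta W_r).$$
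There are two cases. If $\supp u_n$ meets $\{\gr\leq3r\}$, then $\gr\leq30r$ on this support. There we use $W_r\leq\Vnn$, Lemma~\ref{lem:sharp} and~\eqref{eq:size}, and find
$$B\geq cH^0\geq c\eta^2K^{4/3}/r,$$
which is much larger than $K$. Otherwise~\eqref{eq:split} and~\eqref{eq:short} apply on $\supp u_n$. Let $\eps>0$ be small. If $\eta$ is small enough and $K$ is large, Theorem~\ref{thm:LDA} gives
$$B\geq(1-\eps)\int e(\rho_r)-g_KK^{-2/3}D(\rho_r)\geq K(1-\eps)\,I\Big(\frac{g_K}{1-\eps}\Big).$$
Here we used that $\int e(\rho_r)=K\int e(\varrho)$ and $D(\rho_r)=K^{5/3}D(\varrho)$. Since $I$ is continuous at $g$, this proves~\eqref{eq:lower}. Together with~\eqref{eq:upper} we obtain (ii).

\medskip
\noindent\textbf{Step 6. Approximate ground states.}
By~\eqref{eq:reduce} and Lemma~\ref{lem:sharp} we have $\cH\geq cH$ for large $K$. The states in (iii) therefore satisfy $\av H\leq CK$. By~\eqref{eq:lower} and (ii) they also satisfy $K^{-2/3}\av{W_r}=o(K)$. Theorem~\ref{thm:LDA} shows that $\av{\int e(\varrho)}$ is bounded, hence so is $\av{D(\varrho)}$. Now~\eqref{eq:reduce},~\eqref{eq:split} and~\eqref{eq:LDA} give $\av\cH\geq K\av{\cE_g(\varrho)}-o(K)$, which is the first claim in (iii).

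The squared Fourier transform of the uniform probability on $B(0,r)$ is at most $C/(1+r^2k^2)$. Therefore
$$K^{5/3}\av{D(\varrho^{\rm el}-Z\varrho)}\leq C\av{\cD_r}\leq CK,$$
by~\eqref{eq:apriori} and~\eqref{eq:compare}. This is the second claim.
\end{proof}

\section{Expansion in the fine structure constant}\label{sec:Salpeter}

We now take static nuclei, $\lambda=0$, and compute $e$ and $\kappa$ to first order in $\alpha$. The answer involves the classical uniform electron gas, about which we recall the following facts from~\cite[Thm.~2.6 and Sec.~3]{LLS-18}.

Let $E_{\rm GC}(f)$ be the infimum of $\bE\Vnn-D(f)$ over all random finite configurations of points with mean density $f$. This functional is subadditive, and it is non-positive, as the Poisson process shows. There is a constant $\eU$ such that $E_{\rm GC}(\1_{Q_\ell})\geq\eU\ell^3$ for all integers $\ell$. This bound is attained up to $o(\ell^3)$ by random configurations of exactly $\ell^3$ points. By subadditivity and non-positivity, we have for integer $\ell$
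\begin{equation}
E_{\rm GC}(f)\geq\eU\,\ell^3\qquad\text{whenever }0\leq f\leq\1_{Q_\ell}.
\label{eq:UEG}
\end{equation}
It is known that $-1.4508\leq\eU\leq-1.4442$, see~\cite{LieNar,LLS-18,LLS-19}.

Let $c_{\rm TF}=\frac34(3\pi^2)^{1/3}$, let $c_{\rm D}=c_{\rm TF}/\pi$ be Dirac's exchange constant, and set
$$c_Z=Z^2|\eU|+c_{\rm D}Z^{4/3}.$$
Chandrasekhar's equation of state is
$$e_{\rm Ch}(\rho)=M\rho+\frac2{(2\pi)^3}\int_{|p|\leq(3\pi^2Z\rho)^{1/3}}\sqrt{p^2+m^2}\,dp.$$

\begin{theorem}[Coulomb correction]\label{thm:Salpeter}
Let $\lambda=0$. For all $0<\alpha<\alpha_*$ and $\rho>0$ we have
\begin{equation}
e(\rho)\leq e_{\rm Ch}(\rho)-\alpha\,c_Z\,\rho^{4/3},\qquad\kappa\leq c_{\rm TF}Z^{4/3}-\alpha\,c_Z.
\label{eq:Salpeter}
\end{equation}
As $\alpha\to0$ with the other parameters fixed, both bounds are equalities up to $o(\alpha)$.
\end{theorem}

The mass $M_{\rm Ch}$ is obtained by putting $\kappa=c_{\rm TF}Z^{4/3}$ in~\eqref{eq:mass}, so the theorem implies~\eqref{eq:intro_Salpeter}. For the physical value of $\alpha$, it shows that the critical mass of the model lies below $M_{\rm Ch}$ by at least $2.5\%$ for carbon and $6\%$ for iron. Salpeter's lattice term~\cite{Sal} is our term $Z^2|\eU|$, with $|\eU|$ replaced by the ion-sphere value $1.4508$. His exchange term differs from ours, because~\eqref{eq:H} contains neither Dirac spinors nor retardation.

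\begin{proof}
We allow $m\geq0$, so that $\kappa$ is included as a special case. We drop the constant $MK$ from $H$, and by scaling we assume $\rho=1$. Then $H=T+\alpha V$, where $T=\sum_it(p_i)$ and $t(p)=\sqrt{p^2+m^2}$. Let $\Pi$ be the projection onto $|p|\leq p_F=(3\pi^2Z)^{1/3}$, for both spin states. This Fermi sea has density $Z$. Its kinetic and exchange energies per unit volume are
$$\tau:=\frac2{(2\pi)^3}\int_{|p|\leq p_F}t(p)\,dp\qquad\text{and}\qquad\frac12\int\frac{|\Pi(x,0)|^2}{|x|}\,dx=c_{\rm D}Z^{4/3},$$
where spin indices are summed. In this proof, constants do not depend on $\alpha$.

\medskip
\noindent\textbf{Step 1. Upper bound.}
We combine two trial states from~\cite[Sec.~5]{LLS-18}. Take a symmetric random configuration of $\ell^3$ nuclei with density $\1_{Q_\ell}$ and
$$\bE\Vnn\leq D(\1_{Q_\ell})+(\eU+o(1))\ell^3.$$
Displace the nuclei independently according to a radial probability density $\zeta^2$, with $\zeta\in C_c^\infty(B(0,s))$. By Newton's theorem this does not increase $\bE\Vnn$. The new law is absolutely continuous, so its square root is a nuclear wave function. Its density is $u^2=\1_{Q_\ell}\ast\zeta^2$. We have $D(\1_{Q_\ell})-D(u^2)\leq Cs^2\ell^3$, because the smeared Coulomb kernel is non-negative and equals $|x|^{-1}$ for $|x|\geq2s$. At fixed $s$ we also have $\int|\nabla u|^2=O(\ell^2)$.

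For the electrons we take, independently of the nuclei, the quasi-free state with one-particle density matrix $u\Pi u$. Its density is $Zu^2$, so the full state is locally neutral. Since $t$ is $1$-Lipschitz,
$$\av T\leq\tau\ell^3+Z\|u\|_2\|\nabla u\|_2=(\tau+o(1))\ell^3.$$
The Coulomb energy is
\begin{align*}
\av V&=Z^2\big(\av{\Vnn}-D(u^2)\big)-\frac12\iint\frac{u(x)^2u(y)^2|\Pi(x,y)|^2}{|x-y|}\,dx\,dy\\
&\leq\big(-c_Z+Cs^2+o(1)\big)\ell^3.
\end{align*}
The state lives in $Q_{\ell+2s}$. Letting $\ell\to\infty$ and then $s\to0$, we obtain $e(1)\leq\tau-\alpha c_Z$, by the continuity of $e$. This is~\eqref{eq:Salpeter}.

\medskip
\noindent\textbf{Step 2. Reduction to a cell of fixed size.}
For each small $\alpha$, choose $L\geq1/\alpha$ and a locally neutral state $\Gamma$ in $Q_L$ such that $\av K=L^3$ and $\av H\leq(e(1)+\alpha^2)L^3$. Let $\bar\gamma$ be its electronic one-particle density matrix and $n(p)$ its momentum density. We have $\int n=ZL^3$, and $0\leq n\leq2L^3/(2\pi)^3$ by the Pauli principle. Comparing $n$ with the filled Fermi ball gives
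\begin{equation}
\av T-\tau L^3\geq\int_{|p|>p_F}\big(t(p)-t(p_F)\big)\,n(p)\,dp\geq0.
\label{eq:bathtub}
\end{equation}
It is therefore enough to show that $\liminf_{\alpha\to0}L^{-3}\av V\geq-c_Z$.

By Step~1 we have $\av{T+\alpha V}\leq(\tau+\alpha^2)L^3$. With~\eqref{eq:bathtub} and $V\geq-C_0T$, this implies
$$\av V\leq\alpha L^3,\qquad\av T\leq(\tau+C\alpha)L^3,\qquad\av\cA\leq CL^3.$$
We use the bound on $n$ for $|p|\leq p_F+\sqrt\alpha$, and~\eqref{eq:bathtub} for larger momenta. This gives
\begin{equation}
\tr\big((1+|p|)\,\Pi^\perp\bar\gamma\,\Pi^\perp\big)\leq C\sqrt\alpha\,L^3,\qquad\Pi^\perp=1-\Pi.
\label{eq:excited}
\end{equation}
Now fix $\eps$ and apply~\eqref{eq:slideV} with $\ell_0=1$. The error is at most $C\eps L^3$, and $\ell$ belongs to a finite set of integers which does not depend on $\alpha$. Since $\eps$ is arbitrary, it remains to prove that
\begin{equation}
\liminf_{\alpha\to0}\frac1{(L+\ell)^3}\int_{Q_{L+\ell}}\av V_{\Gamma_y}dy\geq-c_Z\,\ell^3
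\label{eq:goal}
\end{equation}
for each fixed integer $\ell$. From now on constants may depend on $\ell$ and $\theta$.

\medskip
\noindent\textbf{Step 3. The electrons in a cell.}
We draw $y$ uniformly in $Q_{L+\ell}$ and, independently, the nuclear configuration according to $\Gamma$. Given the nuclei, the electrons are in a conditional state with a one-particle density matrix $\gamma$, and $\bE\gamma=\bar\gamma$. We measure the particles and the holes near the cell by $\xi=\xi_1+\xi_2$, where
$$\xi_1=\tr\big((1+|p|)\,\theta_y\Pi^\perp\gamma\,\Pi^\perp\theta_y\big),\qquad\xi_2=\tr\big(\theta_y\Pi(1-\gamma)\Pi\theta_y\big).$$
By~\eqref{eq:slideT} and~\eqref{eq:excited} we have $\bE\xi_1\to0$. Since $\Gamma$ lives in $Q_L$, we have $\1_{Q_L^c}\Pi\bar\gamma^{1/2}=-\1_{Q_L^c}\Pi^\perp\bar\gamma^{1/2}$, and therefore
$$\tr(\1_{Q_L}\Pi\bar\gamma\Pi)\geq ZL^3-2\tr(\Pi^\perp\bar\gamma)=(Z-o(1))L^3.$$
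Moreover $\bE\theta_y^2\geq(L+\ell)^{-3}\|\theta_0\|_2^2\,\1_{Q_L}$ and $\tr(\theta_y\Pi\theta_y)=Z\|\theta_0\|_2^2$. Hence $\bE\xi_2\to0$ as well, and so $\bE\xi\to0$.

Let $\av{\cdot}'$ be the expectation in the conditional electronic state, localized by $\theta_y$. We claim that
\begin{gather}
\av{\Te}'\leq C(1+\xi),\label{eq:cellT}\\
\sup_{R\in\R^3}\bigg|\Big\langle\sum_i\frac1{|x_i-R|}\Big\rangle'-Z\int\frac{\theta_y(x)^2}{|x-R|}\,dx\bigg|\leq C\big(\xi+\sqrt\xi\big),\label{eq:cellen}\\
\av{\Vee}'\geq Z^2D(\theta_0^2)-c_{\rm D}Z^{4/3}\ell^3-\omega(\xi),\label{eq:cellee}
\end{gather}
for a deterministic function $\omega$ which tends to $0$ at the origin.

Let $\Lambda=(1+|p|)^{1/2}$ and write
$$\gamma-\Pi=\Pi^\perp\gamma\,\Pi^\perp+\Pi\gamma\,\Pi^\perp+\Pi^\perp\gamma\,\Pi-\Pi(1-\gamma)\Pi.$$
The operators $\Lambda\theta_y\Pi$ and $\Lambda^2\theta_y\Pi$ are Hilbert--Schmidt. By the Cauchy--Schwarz inequality, the trace norm of $\Lambda\theta_y(\gamma-\Pi)\theta_y\Lambda$ is thus at most $\xi_1+C\sqrt{\xi_1}+C\sqrt{\xi_2}$. This gives~\eqref{eq:cellT} and, with Kato's inequality,~\eqref{eq:cellen}.

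For~\eqref{eq:cellee} we translate the cell to the origin and consider any sequence of electronic states with $\xi\to0$. For $\|f\|_2=1$, the creation and annihilation operators satisfy
$$\av{a^*(\Pi^\perp\theta_0f)\,a(\Pi^\perp\theta_0f)}\leq\xi_1,\qquad\av{a(\Pi\theta_0f)\,a^*(\Pi\theta_0f)}\leq\xi_2.$$
We put the product $a^*(\theta_0f_1)a^*(\theta_0f_2)a(\theta_0f_3)a(\theta_0f_4)$ in normal order with respect to the Fermi sea. Fermionic creation and annihilation operators are bounded, so every term which is not fully contracted has expectation $O(\sqrt\xi)$. Between product vectors, the localized two-particle density matrix therefore converges to that of the quasi-free state with one-particle density matrix $\theta_0\Pi\theta_0$.

We may assume that $\av{\Vee}'$ stays bounded. Since $|x-x'|^{-1}\geq c$ in the cell, these density matrices are then bounded in trace norm, and the convergence is weak-$*$. By Fatou's lemma, $\liminf\av{\Vee}'$ is at least the repulsion in the quasi-free state. This equals $Z^2D(\theta_0^2)$ minus an exchange term, which is at most $c_{\rm D}Z^{4/3}\ell^3$. We have proved~\eqref{eq:cellee}.

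\medskip
\noindent\textbf{Step 4. The nuclei in a cell.}
Keep each nucleus with probability $\theta_y(R_j)^2$, and let $K'$ be the number of nuclei kept. The average in~\eqref{eq:goal} is $\bE\av V'$, where $V$ is formed with these nuclei. Choose $s=s_\alpha\to0$ such that $\bE\xi/s\to0$, and let
$$\cG=\big\{\xi\leq s,\quad K'\leq s^{-1/4}\big\}.$$
Since $\bE K'\leq\ell^3$, we have $\bP(\cG)\to1$. Outside $\cG$ we use $V\geq-C_0\Te$ and~\eqref{eq:cellT}, which give $\bE[\1_{\cG^c}\av V']\geq-o(1)$. On $\cG$,~\eqref{eq:cellen} and~\eqref{eq:cellee} give
$$\av V'\geq Z^2\bigg(\Vnn-\sum_j\int\frac{\theta_y(x)^2}{|x-R_j|}\,dx+D(\theta_0^2)\bigg)-c_{\rm D}Z^{4/3}\ell^3-o(1),$$
with a uniform error.

Translate the kept nuclei by $-y$, and replace them by the empty configuration outside $\cG$. Since $y$ is uniform and $\av K_\Gamma=L^3$, this random configuration has a mean density
$$f\leq\frac{L^3}{(L+\ell)^3}\,\theta_0^2\leq\1_{Q_\ell}.$$
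By~\eqref{eq:UEG} we have $\bE[\1_\cG\Vnn]\geq D(f)+\eU\ell^3$. Completing the square, we arrive at
$$\bE\av V'\geq Z^2\Big(\eU\ell^3+D(f-\theta_0^2)-\bP(\cG^c)D(\theta_0^2)\Big)-c_{\rm D}Z^{4/3}\ell^3-o(1).$$
Since $D(f-\theta_0^2)\geq0$, this proves~\eqref{eq:goal} and the theorem.
\end{proof}

\end{document}
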